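\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ot}{\otimes}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}

\title{Graded growth of groups and enveloping algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The graded growth of a finitely generated group $G$ over a field $k$ is the function $n\mapsto\dim kG/\varpi^{n+1}$, where $\varpi$ is the augmentation ideal. We determine, up to a rescaling of $n$, all functions which arise in this way and are not polynomially bounded. In characteristic $p$ they are the functions $\exp\int_1^n\theta(\log x)\,dx$ with $\theta$ convex, non-increasing and $\theta(\la)\ge e^{-\la/2}$. In characteristic zero, $e^{\la}\theta(\la)$ must in addition be non-decreasing. The same two lists describe the growth of the restricted and of the universal enveloping algebras of finitely generated Lie algebras.
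\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The powers of the augmentation ideal $\varpi$ of a group algebra have long been used to study the growth of groups. The function $g_{G,k}(n)=\dim kG/\varpi^{n+1}$, which we call the graded growth of $G$, is a lower bound for the word growth. R. Grigorchuk \cite{Gr} proved that in characteristic $p$ it is either polynomially bounded or at least of type $e^{\sqrt n}$, and deduced his gap theorem for residually-$p$ groups; see also \cite{BaGr}. By \cite{Je,Qu}, $g_{G,k}$ is the growth function of an enveloping algebra, ordinary or restricted. The growth of enveloping algebras has its own history, which goes back to the examples of intermediate growth of M. Smith \cite{Sm} and to the work of A. Lichtman \cite{Li}.

In this article we solve the inverse problem for these functions: which functions are graded growth functions of finitely generated groups, and which are growth functions of enveloping algebras? Outside the polynomial range, the answer consists of the functions
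\[ \exp\int_1^n\theta(\log x)\,dx, \]
where $\theta$ is convex, non-increasing and at least $e^{-\la/2}$. This is the complete list for groups in characteristic $p$ and for restricted enveloping algebras (theorem \ref{mainp}). For groups in characteristic zero and for universal enveloping algebras there is exactly one more condition, namely that $e^\la\theta(\la)$ be non-decreasing (theorem \ref{main0}). The lower bound on $\theta$ sharpens the known gap. The convexity is an obstruction of another kind, and it excludes submultiplicative functions which are as close to exponential as one wishes (corollary \ref{holes}).

For associative algebras, the inverse problem was solved by J. Bell and E. Zelmanov \cite{BeZe}, after work of A. Smoktunowicz and L. Bartholdi \cite{SmBa}. B. Greenfeld \cite{Gre} has recently treated Jordan algebras, and Lie algebras of polynomially bounded growth. The results on enveloping algebras that we know of compute the growth when that of the Lie algebra is regular, or provide families of examples. V. Petrogradsky \cite{Pe1,Pe2} obtained in this way a scale of intermediate growth types for Lie algebras and groups, and he constructed oscillating examples in \cite{Pe3}. In the recent preprint \cite{AG}, $g_{G,k}$ is called the algebraic growth, and it is estimated when the ranks of the lower central factors lie between two rescalings of a non-decreasing function. We make no assumption on these ranks.

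Several known devices enter our construction of groups. We use elementary matrices over a non-commutative ring, and control their Lie algebra by the Steinberg relations, as in \cite{KaLo}. The degree of a matrix entry is prescribed modulo $3$ by its position, as in the matrix description of smash products by cyclic groups in \cite[\S 3]{GHL}. The rings are built from nested sets of words, as in \cite{SmBa}, and the groups are assembled by a diagonal product, a method used for word growth in \cite{KaPa}. On the analytic side, we approximate a logarithmically convex function by a sum of exponentials, in the spirit of \cite{ClKo}.

Section \ref{secgen} contains the definitions and the two main theorems. The conditions are shown to be necessary in Section \ref{secnec}. In Section \ref{secgr} we construct groups whose nilpotent quotients have prescribed ranks, and in Section \ref{secreal} we choose these ranks so as to obtain a given $\theta$. Some consequences and questions are collected in Section \ref{secfur}.

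\section{Graded growth and Lie algebras}\label{secgen}

\subsection{General facts}

For non-decreasing functions we write $f\sim g$ if there is a constant $C$ such that $f(n)\le g(Cn)$ and $g(n)\le f(Cn)$ for all large $n$. Functions of an integer are extended to real arguments by taking integer parts. We treat two cases in parallel.

In the \emph{ordinary case}, the group algebra is taken over a field $k$ of characteristic zero and $(G_n)$ is the lower central series of $G$. We set $R=\Z$, and $\rk$ denotes the Hirsch length of a finitely generated nilpotent group.

In the \emph{restricted case}, $k$ has characteristic $p$ and $G_n=G\cap(1+\varpi^n)$ is the Zassenhaus series, whose terms contain those of the lower central series. We set $R=\F_p$, and $\rk Q=\log_p|Q|$ for a finite $p$-group $Q$.

In both cases, a surjection $G\to H$ maps $G_n$ onto $H_n$, and $\rk$ is additive in exact sequences. For $G$ finitely generated, set
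\[ \rho_G(n)=\rk(G/G_{n+1}),\qquad L(G)=\bigoplus_{n\ge1}(G_n/G_{n+1})\ot_Rk. \]

\begin{theorem}\cite{Je,Qu}\label{JQ}
The algebra $\bigoplus_n\varpi^n/\varpi^{n+1}$ is isomorphic to the universal enveloping algebra $U(L(G))$ in the ordinary case, and to the restricted enveloping algebra $u(L(G))$ in the restricted case. The Lie algebra, resp. restricted Lie algebra, $L(G)$ is generated in degree one.
\end{theorem}

More generally, let $L=\bigoplus_{i\ge1}L_i$ be a graded Lie algebra over any field (ordinary case) or a graded restricted Lie algebra (restricted case), generated by the finite dimensional space $L_1$. Let $d_1\le d_2\le\cdots$ be the degrees of a homogeneous basis and set $\rho(n)=\#\{l: d_l\le n\}$. For $L=L(G)$ we have $\rho=\rho_G$. By the PBW theorem, the growth function of $U(L)$, resp. $u(L)$, is
\begin{equation}\label{PBW}
g(n)=\#\Big\{(e_l)\ :\ \sum_ld_le_l\le n\Big\},
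\end{equation}
where the $e_l$ are non-negative integers, smaller than $p$ in the restricted case.

If a finitely generated $L$ is not graded, we filter it by the degree in the generators, a $p$-th power multiplying the degree by $p$. A PBW basis adapted to this filtration shows that the enveloping algebras of $L$ and of $\operatorname{gr}L$ have the same growth function. So it is enough to consider graded algebras.

Let $L^\circ$ be the ordinary Lie subalgebra generated by $L_1$, and $\rho^\circ$ its counting function. In the ordinary case $L^\circ=L$. In the restricted case, $L$ is spanned by the iterated $p$-th powers of a homogeneous basis of $L^\circ$, so
\begin{equation}\label{hull}
\rho^\circ(n)\le\rho(n)\le\sum_{e\ge0}\rho^\circ(n/p^e)\le n\rho^\circ(n).
\end{equation}
If $L^\circ$ is finite dimensional, then $g$ is polynomially bounded, since the enveloping algebra is a quotient of $U(L^\circ)$. We leave this classical case aside.

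\subsection{Profiles and the main theorems}

\begin{definition}
A profile is a continuous, convex, non-increasing function $\theta$ on $[0,\infty)$ such that $\theta(\la)\ge e^{-\la/2}$ for all $\la$. It is called regular if $e^\la\theta(\la)$ is non-decreasing. We set $S_\theta(n)=\int_1^n\theta(\log x)\,dx$.
\end{definition}

For example, $e^{(\al-1)\la}$ is a regular profile for $1/2\le\al\le1$, and then $e^{S_\theta}\sim\exp(n^\al)$. Since $S_\theta(2n)-S_\theta(n)$ tends to infinity, adding a constant to $S_\theta$ does not change the class of $e^{S_\theta}$.

In the next two statements, $g$ is a non-decreasing function which is not bounded by a polynomial.

\begin{theorem}\label{main0}
Let $k$ be any field. The following conditions are equivalent:
\begin{enumerate}
\item $g\sim g_{G,\Q}$ for a finitely generated group $G$;
\item $g$ is equivalent to the growth function of $U(L)$ for a finitely generated Lie algebra $L$ over $k$;
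\item $g\sim e^{S_\theta}$ for a regular profile $\theta$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{mainp}
Let $k$ be a field of characteristic $p>0$. The following conditions are equivalent:
\begin{enumerate}
\item $g\sim g_{G,k}$ for a finitely generated group $G$;
\item $g$ is equivalent to the growth function of $u(L)$ for a finitely generated restricted Lie algebra $L$ over $k$;
\item $g\sim e^{S_\theta}$ for a profile $\theta$.
\end{enumerate}
\end{theorem}

In both theorems, $G$ can be chosen with four generators.

\section{Necessary conditions}\label{secnec}

In this section, $L$ is graded as above and $L^\circ$ is infinite dimensional. Then $L_i\ne0$ for every $i$, and $\rho^\circ(n)\ge n+1$ for all integers $n\ge1$.

\subsection{An inequality for graded Lie algebras}

\begin{proposition}\label{ineq}
There is a constant $C_0\ge1$ such that
\[ \frac{\log\rho(N)}{N}\le C_0\,\frac{\log\rho(x)}{x}\qquad\text{for all real }N\ge x\ge1. \]
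\end{proposition}

\begin{proof}
By \eqref{hull} we have $\rho^\circ\le\rho\le(\rho^\circ)^2$, so we may assume that $L=L^\circ$. Fix an integer $n\ge1$ and set $I=\bigoplus_{i>n}L_i$. Then $M=I/[I,I]$ is a graded $L/I$-module generated by $M_{n+1}$. Its associated graded module for the PBW filtration is a quotient of $\operatorname{Sym}(L/I)\ot M_{n+1}$. Taking standard monomials for a monomial order, we find a homogeneous basis of $M$ indexed by a set $\Sigma$ of symbols $mv$. Here $v$ belongs to a basis of $M_{n+1}$, and $m$ is a commutative monomial in variables of degree at most $n$. If $mv\in\Sigma$ and $m'$ divides $m$, then $m'v\in\Sigma$.

Let $\Sigma_0\subset\Sigma$ consist of the elements of degree at most $3n+1$, so that $|\Sigma_0|\le\rho(3n+1)$. A monomial $m$ of degree $w$ is a product $m_1\cdots m_t$ of monomials of degree at most $2n$, with $1\le t\le w/n+1$. Hence an element $mv\in\Sigma$ of degree $e=w+n+1$ is determined by a non-empty word $(m_1v,\dots,m_tv)$ in the alphabet $\Sigma_0$, of length at most $e/n$.

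The Lie algebra $I$ is spanned by left-normed brackets of homogeneous lifts of our basis of $M$. Concatenate the words attached to the entries of such a bracket, marking the first letter of each. A bracket of degree at most $N$ is then determined by a word of length at most $N/n$ in $2|\Sigma_0|$ letters. Therefore
\[ \rho(N)\le\rho(n)+\big(2\rho(3n+1)+1\big)^{N/n}. \]
For $x\ge4$ we apply this with $n=\lfloor(x-1)/3\rfloor\ge x/7$. For $x<4$ it suffices to note that $\rho(x)\ge2$ and that $N^{-1}\log\rho(N)$ is bounded.
\end{proof}

Consequently, either $\log\rho(n)=o(n)$, or $\rho(n)\ge e^{cn}$ for some $c>0$ and all $n\ge1$. In the second case $g\sim e^n$.

\subsection{The Legendre transform}

Let $\Phi,\Psi$ be non-negative non-increasing functions defined for small $s>0$. We write $\Phi\approx\Psi$ if $\Phi(Cs)\le\Psi(s)$ and $\Psi(Cs)\le\Phi(s)$ for some $C$ and all small $s$. Set $\Phi^*(n)=\inf_s(\Phi(s)+sn)$. As $\Phi^*(n)=o(n)$, only small values of $s$ matter when $n$ is large. Hence
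\begin{equation}\label{Leg}
\Phi\approx\Psi\quad\Longrightarrow\quad e^{\Phi^*}\sim e^{\Psi^*}.
\end{equation}

Put $\phi(x)=-\log(1-e^{-x})$ in the ordinary case and $\phi(x)=\log\sum_{i=0}^{p-1}e^{-ix}$ in the restricted case. In the latter, the function $-x^{-1}\log(\phi(x)/\log p)$ is positive and continuous, with positive finite limits at $0$ and $\infty$. So there are constants $c,C>0$ such that
\begin{equation}\label{fermi}
e^{-Cx}\log p\le\phi(x)\le e^{-cx}\log p\qquad(x\ge0).
\end{equation}

\begin{proposition}\label{taub}
Assume that $\log\rho(n)=o(n)$ and set $\Phi(s)=\sum_l\phi(sd_l)$. Then $g\sim e^{\Phi^*}$.
\end{proposition}

\begin{proof}
By \eqref{PBW}, $g(n)e^{-sn}\le e^{\Phi(s)}$ for all $s$, so $g\le e^{\Phi^*}$.

For the converse, let $\mu=-\phi'$, a positive decreasing function. For $x\ge1$, both $\phi(x)$ and $\mu(x)$ lie between two constant multiples of $e^{-x}$. Given a large integer $n$, define $s$ by $\sum_ld_l\mu(sd_l)=n$, and put $x_l=sd_l$ and $h=sn$. Then $s\to0$ as $n\to\infty$, and
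\[ h=\sum_lx_l\mu(x_l),\qquad\Phi^*(n)=\Phi(s)+h,\qquad\Phi^*(n/2)\le\Phi^*(n)-h/2. \]
Every positive integer occurs among the $d_l$, so $n\ge\mu(1)\sum_{i\le1/s}i$. Thus $1/s=O(\sqrt n)$ and $h\ge c\sqrt n$. Moreover, at most $n/\mu(1)$ indices satisfy $x_l<1$.

Let $D=6C_0s^{-1}\log n$, and define
\[ I=\{l:d_l\le D\}\ \text{ if }\rho(D)\le n^3,\qquad I=\{l:l\le n^2\}\ \text{ if }\rho(D)>n^3. \]
In either case, $d_l\le D$ for $l\in I$, and $x_l\ge1$ for $l\notin I$. Set $S_I=\sum_{l\in I}(\phi(x_l)+x_l\mu(x_l))$. There is a constant $C_1$ such that
\begin{equation}\label{defect}
\Phi^*(n)-S_I\le C_1\sum_{l\notin I}x_l\mu(x_l)\le C_1h.
\end{equation}

Choose independent random exponents $e_l$, $l\in I$, where $e_l$ takes each allowed value $i$ with probability $\exp(-ix_l-\phi(x_l))$. Let $X=\sum_{l\in I}d_le_l$. The mean of $e_l$ is $\mu(x_l)$, so $\mathbb EX\le n$. Its variance is $\mu(x_l)(1+\mu(x_l))$ in the ordinary case and is at most $p\mu(x_l)$ in the restricted case. In both cases $x_l^2\operatorname{Var}e_l=O((1+x_l)x_l\mu(x_l))$, whence
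\[ \operatorname{Var}X=O(s^{-2}h\log n)=o(n^2). \]
So $|X-\mathbb EX|\le n/4$ with probability at least $1/2$. Each outcome with this property has probability at most $\exp(-S_I+h/4)$. It follows that at least $\frac12\exp(S_I-h/4)$ vectors $(e_l)$ supported on $I$ have weight at most $2n$.

Suppose that $\rho(D)\le n^3$. Proposition \ref{ineq} gives $\rho(N)\le e^{sN/2}$ for $N\ge D$. The sum in \eqref{defect} is then
\[ O\Big(\sum_{N>D}sNe^{-sN/2}\Big)=O(s^{-1}e^{-sD/4})=O(1). \]
Hence $\log g(2n)\ge\Phi^*(n)-h/4-O(1)\ge\Phi^*(n/2)$.

Suppose that $\rho(D)>n^3$, and let $m=\lceil C_1h/\log n\rceil\le n$. We can modify each of the above vectors by setting $e_l=1$ for $m$ of the indices $n^2<l\le n^3$. There are at least $n^m\ge e^{C_1h}$ ways to do so, and the weight increases by at most $mD=O(n)$. By \eqref{defect}, we get $\log g(Cn)\ge\Phi^*(n)-h/4-O(1)\ge\Phi^*(n/2)$ for a constant $C$.
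\end{proof}

\begin{corollary}\label{nec}
We have $g\sim e^{S_\theta}$ for a profile $\theta$, which is regular in the ordinary case.
\end{corollary}

\begin{proof}
If $g\sim e^n$, take $\theta=1$. Otherwise proposition \ref{taub} applies. Let $\Psi=\Phi$ in the ordinary case and $\Psi(s)=\log p\sum_le^{-sd_l}$ in the restricted case. By \eqref{Leg} and \eqref{fermi}, $g\sim e^{\Psi^*}$.

The function $\nu=-\Psi'$ is a decreasing bijection of $(0,\infty)$. It is a sum of exponentials with positive coefficients, so $\log\nu$ is convex. Therefore $\theta(\la)=\nu^{-1}(e^\la)$ is convex and decreasing. The derivative of $\Psi^*$ at $n$ is $\theta(\log n)$, so $\Psi^*-S_\theta$ is constant. In the ordinary case, $s\nu(s)=\sum_lsd_l/(e^{sd_l}-1)$ is decreasing in $s$, which means that $e^\la\theta(\la)$ is increasing.

Finally, $\nu(s)\ge cs^{-2}$ for small $s$, because all the $L_i$ are non-zero. So $\theta(\la)\ge c'e^{-\la/2}$ on $[0,\infty)$ with $c'>0$. Replacing $\theta(\la)$ by $C\theta(\la+\log C)$ multiplies $c'$ by $\sqrt C$, and it preserves the other properties and the class of $e^{S_\theta}$.
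\end{proof}

\section{Matrix groups over a ring with an automorphism}\label{secgr}

The goal of this section is the following result, valid in both cases.

\begin{theorem}\label{ranks}
Let $(b_j)_{j\ge1}$ be integers such that, for some constant $C$,
\[ b_j\ge8\cdot4^j,\qquad\log b_j\le C\,4^{j-i}\log b_i\qquad(j\ge i\ge1). \]
Then there are a group $G$ with four generators and a constant $K$ such that
\[ \rho_G(4^j)\le b_1+\cdots+b_j\le\rho_G(8K4^j)\qquad\text{for all }j\ge1. \]
\end{theorem}

\subsection{Definition and upper bound}

Let $\mcA=\bigoplus_{r\ge1}\mcA_r$ be the free associative $R$-algebra without unit on generators $Y_c$, $c\in\Z$, and let $\sigma$ be the automorphism $Y_c\mapsto Y_{c+1}$. We identify the $R$-module $\mcA_r$ with the group ring $R[\Z^r]$ by sending $Y_{c_1}\cdots Y_{c_r}$ to $(c_1,\dots,c_r)$. Let $\varpi_r$ be its augmentation ideal, and set $\mcA_r^D=\varpi_r^{\max(D-r,0)}$. This module is spanned by the products
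\begin{equation}\label{prod}
\big((\sigma-1)^{a_1}Y_{c_1}\big)\cdots\big((\sigma-1)^{a_r}Y_{c_r}\big),\qquad r+a_1+\cdots+a_r\ge D.
\end{equation}
We have $\mcA_r^D\mcA_{r'}^{D'}\subset\mcA_{r+r'}^{D+D'}$ and $(\sigma-1)\mcA_r^D\subset\mcA_r^{D+1}$.

Let $J=\bigoplus_rJ_r$ be a graded ideal with $\sigma(J)=J$. We index the rows and columns of $3\times3$ matrices by $\Z/3\Z$, and we write $e_{\al\be}(u)$ for the elementary matrices.

\begin{definition}
The group $\Ga(J)$ is the subgroup of $GL_3(R\oplus\mcA/J)\rtimes\langle\tau\rangle$ generated by $\tau$, $e_{12}(Y_0)$, $e_{23}(Y_0)$ and $e_{31}(Y_0)$. Here $\tau$ has infinite order and acts by $\sigma$.
\end{definition}

\begin{proposition}\label{stein}
Let $N\ge1$ and $\delta=\sum_{r\ge2}\dim_kk\ot_R\big(\mcA_r/(J_r+\mcA_r^{N+1})\big)$. Then
\[ \rho_{\Ga(J)}(N)\le N\big(1+3N+6\delta+3\delta(N+\delta)\big). \]
If $\delta=0$, then $\rho_{\Ga(J)}(N)\le8N$.
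\end{proposition}

\begin{proof}
Write $\Ga=\Ga(J)$ and $L=L(\Ga)$. For distinct $\al,\be,\ga$, we have
\[ [e_{\al\ga}(u),e_{\ga\be}(v)]=e_{\al\be}(uv),\qquad[\tau,e_{\al\be}(u)]=e_{\al\be}((\sigma-1)u). \]
We claim that $e_{\al\be}(u)\in\Ga_D$ if $u\in\mcA_r^D$ and $r\equiv\be-\al\not\equiv0\pmod3$. By additivity we may take $u$ of the form \eqref{prod}. For $r=1$ we use the second relation. If $r\ge2$, we cut $u$ after the first factor when $r\equiv2$, and after the second when $r\equiv1$. Neither piece has length divisible by $3$, so the claim follows by induction from the first relation.

Let $X_{\al\be}\subset L$ be the span of the classes in $L_D$ of these elements, for all $D$. The relations between elementary matrices give
\[ [X_{\al\ga},X_{\ga\be}]\subset X_{\al\be},\qquad[\bar\tau,X_{\al\be}]\subset X_{\al\be},\qquad[X_{\al\be},X_{\al'\be'}]=0\ \text{ if }\be\ne\al',\ \be'\ne\al. \]
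The proof of the claim also shows that $X_{21}=[X_{23},X_{31}]$, and likewise after a cyclic permutation of the indices.

Set $H_{\al\be}=[X_{\al\be},X_{\be\al}]$. By the Jacobi identity, $H_{\al\be}$ normalizes $X_{\al'\be'}$ whenever $\{\al',\be'\}\ne\{\al,\be\}$. Moreover,
\[ H_{12}=[X_{12},[X_{23},X_{31}]]\subset H_{13}+H_{23}, \]
so $H_{12}$ normalizes $X_{12}$ and $X_{21}$ as well, and similarly for $H_{23}$ and $H_{31}$. Thus $k\bar\tau+\sum X_{\al\be}+\sum H_{\al\be}$ contains $L_1$ and is stable under $\operatorname{ad}L_1$. It therefore contains $L^\circ$.

The class of $e_{\al\be}(u)$ in $L_D$ vanishes for $u\in(J_r\cap\mcA_r^D)+\mcA_r^{D+1}$. So, in degrees up to $N$, the space $X_{\al,\al+1}$ has dimension at most $N+\delta$. The space $X_{\al+1,\al}$ involves only $r\ge2$, and has dimension at most $\delta$ in these degrees. Hence
\[ \rho^\circ(N)\le1+3N+6\delta+3\delta(N+\delta). \]
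If $\delta=0$, the same count gives $\rho^\circ(M)\le4M$ for all $M\le N$. Both assertions now follow from \eqref{hull}.
\end{proof}

We will need another basis of $\mcA_r$. The elements $q_a=(t-1)^at^{-\lfloor a/2\rfloor}$, $a\ge0$, form a basis of $R[t^{\pm1}]$. The elements $q_0,\dots,q_{2n}$ have the same span as $t^{-n},\dots,t^n$, and the $q_b$ with $b\ge a$ span the ideal generated by $(t-1)^a$. We identify $\mcA_r$ with $R[t^{\pm1}]^{\ot r}$ by
\begin{equation}\label{gaps}
Y_{c_1}\cdots Y_{c_r}\longleftrightarrow t^{c_2-c_1}\ot\cdots\ot t^{c_r-c_{r-1}}\ot t^{-c_r}.
\end{equation}
This is a change of basis of $\Z^r$, so $q_{a_1}\ot\cdots\ot q_{a_r}$ lies in $\varpi_r^{a_1+\cdots+a_r}$.

\subsection{Unipotent quotients}

Let $(b_j)$ be as in theorem \ref{ranks}. We call $j$ \emph{high} if $j\ge2$ and $b_j\ge4^{12j}$, and \emph{low} otherwise. Let $\iota(j)$ be the largest low index not exceeding $j$, and put $n_j=4^{\iota(j)}$. We define a set $W_j$ of $w_j$ words, all of length $4^j/n_j$, in the letters $z_a$ with $2n_j<a\le3n_j$:
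\begin{itemize}
\item if $j$ is low, $W_j$ is the set of all these letters, and $w_j=4^j$;
\item if $j$ is high, $w_j=\min(w_{j-1}^4,\lfloor b_j^{1/12}\rfloor)$, and $W_j$ is any set of $w_j$ concatenations of four words of $W_{j-1}$.
\end{itemize}
Let $v_i=4^i$ for $i$ low and $v_i=\lfloor b_i^{1/12}\rfloor$ for $i$ high. There is an $\epsilon>0$ such that $v_i\ge b_i^\epsilon$ for all $i$. Each $w_j$ equals $v_i^{4^{j-i}}$ for some $i\le j$, so $w_j\ge b_j^{\epsilon/C}$. We fix a power $K$ of $4$ such that $w_j^K\ge b_j$ for all $j$, and we set $M_j=8K4^j$ for $j\ge0$.

Fix $j\ge1$ and write $n=n_j$. Let $W_j^K$ be the set of concatenations of $K$ words of $W_j$. Let $A_j$ be the unital monomial $R$-algebra whose non-zero words are the factors of the words of $W_j^K$. Let $P=R[t^{\pm1}]/(t-1)^{3n+1}$, with basis $q_0,\dots,q_{3n}$. The matrix algebra $B_j=\End_R(P)\ot A_j$ acts faithfully on $P\ot A_j$. It contains the multiplication by $t$ and the element $y$ given by
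\[ y(f\ot v)=1\ot\ell(f)v,\qquad\ell(q_a)=\begin{cases}0&\text{if }a\le2n,\\ z_a&\text{if }2n<a\le3n,\end{cases} \]
where $\ell$ is linear. Define $\pi_j:\mcA\to B_j$ by $\pi_j(Y_c)=t^cyt^{-c}$. Its kernel is graded and invariant under $\sigma^{\pm1}$. Since $\ell(t^c)=0$ for $|c|\le n$, we have
\begin{equation}\label{local}
\pi_j(Y_cY_{c'})=0\qquad\text{if }|c-c'|\le n_j.
\end{equation}

Let $E^{(j)}\subset GL_3(B_j)$ be generated by the scalar matrix $t$ and by $e_{12}(y)$, $e_{23}(y)$, $e_{31}(y)$. We write $E^{(j)}=F/N^{(j)}$, where $F$ is the free group of rank four.

\begin{lemma}\label{lower}
The group $E^{(j)}_{M_j+1}$ is trivial, and $\rk E^{(j)}_{M_{j-1}+1}\ge b_j$.
\end{lemma}

\begin{proof}
Let $r=K4^j/n$ be the length of the words of $W_j^K$. For a non-zero word $v$, give $q_a\ot v$ the weight $a+(3n+1)|v|$. All weights are smaller than $8nr=M_j$, and both $t-1$ and $y$ raise the weight. So the $M_j$-th power of the augmentation ideal of $E^{(j)}$ acts by zero on $(P\ot A_j)^3$, which gives the first assertion.

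For $w=z_{a_1}\cdots z_{a_r}\in W_j^K$, let $u_w=q_{a_1}\ot\cdots\ot q_{a_r}\in\mcA_r$, in the notation \eqref{gaps}. We have
\[ \pi_j(Y_{c_1}\cdots Y_{c_r})(1\ot1)=t^{c_1}\ot\ell(t^{c_2-c_1})\cdots\ell(t^{c_r-c_{r-1}})\ell(t^{-c_r}). \]
Setting $t=1$ in the first tensor factor therefore sends $\pi_j(u_w)(1\ot1)$ to $w$. So the $\pi_j(u_w)$ are linearly independent over $R$. Now $r\equiv1\pmod 3$ and $a_1+\cdots+a_r>2nr=M_{j-1}$. By the claim in the proof of proposition \ref{stein}, the matrices $e_{12}(\pi_j(u_w))$ lie in $E^{(j)}_{M_{j-1}+1}$. They generate an abelian group of rank $w_j^K\ge b_j$.
\end{proof}

\begin{lemma}\label{upper}
Let $Q^{(j)}=F/\bigcap_{i\ge j}N^{(i)}$. Then $\rho_{Q^{(j)}}(4^j)\le b_j$.
\end{lemma}

\begin{proof}
The group $Q^{(j)}$ is a quotient of $\Ga(J)$ for $J=\bigcap_{i\ge j}\ker\pi_i$. We apply proposition \ref{stein} with $N=4^j$. For $r\ge2$, let $U_r$ be the span of the $Y_{c_1}\cdots Y_{c_r}$ with $0\le c_1,\dots,c_r<N$. Then $\mcA_r=U_r+\varpi_r^N$ and $\varpi_r^N\subset\mcA_r^{N+1}$. By \eqref{local}, $\pi_i(U_r)=0$ as soon as $n_i\ge N$.

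If $j$ is low, then $n_i\ge N$ for all $i\ge j$. So $\delta=0$, and the rank is at most $8N\le b_j$.

Suppose that $j$ is high, and write $n=n_j$. We have $n_i\ge n$ for all $i\ge j$. By \eqref{local}, $q_{a_1}\ot\cdots\ot q_{a_r}$ lies in $J$ if one of $a_1,\dots,a_{r-1}$ is at most $2n$. Otherwise it lies in $\varpi_r^{(r-1)(2n+1)}$. So the terms with $r>N/n$ do not contribute to $\delta$.

Let $2\le r\le N/n$ and $i\ge j$. If $\iota(i)>j$, then $\pi_i(U_r)=0$. Otherwise $n_i=n$, and the words of $W_i^K$ are concatenations of words of $W_j$. Their factors of length $r$ belong to the set $Z_r$ of factors of length $r$ of the words of $W_jW_j$, and $|Z_r|\le(N/n)w_j^2$. For all these $i$, the restriction of $\pi_i$ to $\mcA_r$ factors through one and the same map $\mcA_r\to\End_R(P)\ot RZ_r$: compute with the free algebra on the $z_a$ in place of $A_i$, and discard the words outside $Z_r$. Thus $U_r/(U_r\cap J)$ has rank at most $(3n+1)^2(N/n)w_j^2$, and $\delta\le16N^2w_j^2$. As $N\ge16$, proposition \ref{stein} gives the bound $N^8w_j^4$. This is at most $b_j$, because $N$ and $w_j$ are both at most $b_j^{1/12}$.
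\end{proof}

\subsection{Groups with prescribed ranks}

\begin{proof}[Proof of theorem \ref{ranks}]
We construct normal subgroups $F=T^{(0)}\supset T^{(1)}\supset\cdots$ of $F$ such that
\[ T^{(j)}\supset T^{(j-1)}\cap N^{(j)}\supset F_{M_j+1},\qquad\rk\big(T^{(j-1)}/T^{(j)}\big)=b_j. \]
Suppose that $T^{(j-1)}$ is given. By lemma \ref{lower}, $T^{(j-1)}\cap N^{(j)}$ contains $F_{M_j+1}$. So $F/(T^{(j-1)}\cap N^{(j)})$ is a finitely generated nilpotent group, resp. a finite $p$-group. The image of $T^{(j-1)}$ in this group is isomorphic to its image in $E^{(j)}$, which contains $E^{(j)}_{M_{j-1}+1}$. It thus has rank at least $b_j$. Refining a central series, we can filter it by normal subgroups of the ambient group, with factors of rank at most one. One of the terms yields $T^{(j)}$.

Let $G=F/\bigcap_jT^{(j)}$. It maps onto $F/T^{(j)}$, so $\rho_G(M_j)\ge b_1+\cdots+b_j$. On the other hand, $G$ is a quotient of $F/(T^{(j-1)}\cap\bigcap_{i\ge j}N^{(i)})$. This group maps onto $Q^{(j)}$, with a kernel that embeds in $F/T^{(j-1)}$. By lemma \ref{upper},
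\[ \rho_G(4^j)\le\rk(F/T^{(j-1)})+\rho_{Q^{(j)}}(4^j)\le b_1+\cdots+b_j.\qedhere \]
\end{proof}

\section{Realization of profiles}\label{secreal}

Let $\theta$ be a profile, assumed regular in the ordinary case. If $\theta$ does not tend to $0$, then $e^{S_\theta}\sim e^n$, which is the graded growth of the free group $F$. So we assume that $\theta$ tends to $0$. By convexity, it is then a decreasing bijection from $[0,\infty)$ onto $(0,s_*]$, with $s_*\ge1$.

Define $\nu$ on $(0,s_*]$ by $\nu(\theta(\la))=e^\la$. Put $\omega(s)=s$ in the ordinary case and $\omega(s)=1$ in the restricted case. Our assumptions say that $\log\nu$ is convex, that $\nu(s)\ge\max(1,s^{-2})$, and that $\omega\nu$ is non-increasing. Let $\Psi(s)=\int_s^{s_*}\nu(u)\,du$. Then $\Psi^*=S_\theta+s_*$ on $[1,\infty)$, and for $C\ge1$ we have
\begin{equation}\label{absorb}
\Psi(s/2)\ge\Psi(s)+\tfrac12s\nu(s),\qquad\Psi(s/C)\ge\Psi(s)+(C-1)/s.
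\end{equation}
For $j\ge0$, let $m_j=\min_s\nu(s)e^{4^js}$. The lower bounds on $\nu$ give
\begin{equation}\label{mj}
16^j\le m_j\le m_i^{4^{j-i}}\qquad(j\ge i).
\end{equation}

\subsection{Decomposition into scales}

\begin{lemma}\label{pieces}
There are a bounded function $H_0\ge0$ and continuous non-increasing functions $f_j\ge0$ on $[0,\infty)$, $j\ge1$, vanishing on $[s_*,\infty)$, such that:
\begin{enumerate}
\item $H_0+\sum_jf_j=\omega\nu$ on $(0,s_*]$;
\item $f_j$ is constant on $[0,4^{-j}]$, and $f_j(u)e^{4^{j-1}u}/\omega(u)$ is non-increasing for $u\ge4^{1-j}$;
\item $f_1(0)+\cdots+f_j(0)\le\min\big(m_j,\ \omega(s)\nu(s)e^{4^js}\big)$ for all $s\in(0,s_*]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_j$ be a point where the minimum $m_j$ is attained. The sequence $(s_j)$ is non-increasing and tends to $0$. Set $\nu_j(u)=m_je^{-4^ju}$ for $u\le s_j$, and $\nu_j(u)=\nu(u)$ for $s_j\le u\le s_*$. This function is continuous, and $\nu_j\le\min(m_j,\nu)$.

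The function $(\nu_j-\nu_{j-1})(u)\,e^{4^{j-1}u}$ vanishes on $[s_{j-1},s_*]$. It is clearly non-increasing on $(0,s_j]$. It is also non-increasing on $[s_j,s_{j-1}]$, because the convex function $\nu(u)e^{4^{j-1}u}$ has its minimum at $s_{j-1}$. In particular it is non-negative.

Put $H_j(u)=(\omega\nu_j)(\max(u,4^{-j}))$ and $f_j=H_j-H_{j-1}$ on $[0,s_*]$, and extend $f_j$ by zero. Since $\omega(u)e^{-4^ju}$ is non-increasing for $u\ge4^{-j}$, each $H_j$ is non-increasing. For $u\ge4^{1-j}$ we have $f_j=\omega\cdot(\nu_j-\nu_{j-1})$, while for $u\le4^{1-j}$ the function $H_{j-1}$ is constant. This gives (2), and shows that $f_j$ is non-increasing and non-negative. Property (1) holds because $H_j$ tends to $\omega\nu$.

The sum in (3) is at most $H_j(0)=(\omega\nu_j)(4^{-j})\le\omega(4^{-j})m_j\le m_j$. If $s\ge4^{-j}$, then $\omega(4^{-j})m_j\le\omega(s)\nu(s)e^{4^js}$. If $s\le4^{-j}$, then $H_j(0)\le(\omega\nu)(4^{-j})\le(\omega\nu)(s)$.
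\end{proof}

\begin{proposition}\label{approx}
There are real numbers $0\le\be_j\le3m_j$ such that $\sum_{j\ge1}\be_j\phi(4^js)\approx\Psi(s)$.
\end{proposition}

\begin{proof}
By \eqref{absorb}, to prove that a function $\La$ satisfies $\La\approx\Psi$, it suffices to find $c>0$ such that, for small $s$,
\[ \Psi(s)\le\La(cs)+O(\log(1/s))\qquad\text{and}\qquad\La(s)\le\Psi(cs). \]

\emph{The ordinary case.} Let $\be_j=f_j(0)$ and $\La(s)=\sum_j\be_j\phi(4^js)$. By lemma \ref{pieces} (2), $f_j(u)\le\be_j\chi(4^{j-1}u)$, where $\chi(x)=1$ for $x\le1$ and $\chi(x)=xe^{1-x}$ for $x\ge1$. The integral $\int_x^\infty\chi(v)\,dv/v$ equals $1-\log x$ for $x\le1$ and $e^{1-x}$ for $x\ge1$. It is at most $\phi(x/8)$, since $\phi(v)\ge\max(-\log v,e^{-v})$. Integrating (1) against $du/u$, we get $\Psi(s)\le\La(s/32)+O(\log(1/s))$.

For the other inequality we use $\phi(x)\le\max(-\log x,0)+2e^{-x}$. As $f_j=\be_j$ on $[0,4^{-j}]$, the logarithmic terms contribute at most $\Psi(s)$ to $\La(s)$. Put $h=(\omega\nu)(s/2)$. By (3),
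\[ \sum_j\be_je^{-4^js}=\int_0^\infty se^{-sx}\sum_{4^j\le x}\be_j\,dx\le h\int_0^\infty se^{-sx/2}\,dx=2h. \]
Since $\nu(u)\ge h/u$ for $u\le s/2$, we obtain $\La(s)\le\Psi(s)+4h\le\Psi(e^{-4}s/2)$.

\emph{The restricted case.} Let $I_j(u)=\int_u^\infty f_j$ and $\be_j=I_j(0)/\log p$. In view of \eqref{fermi}, we may work with $\La(s)=\sum_jI_j(0)e^{-4^js}$. By (2),
\[ I_j(0)\ge4^{-j}f_j(0),\qquad I_j(u)\le8\cdot4^{-j}f_j(u)\quad(u\ge0). \]
The second inequality and (3) give $\be_j\le3m_j$. Since $I_j'=-f_j$, it also gives $I_j(u)\le I_j(0)e^{-4^ju/8}$. Hence $\Psi(s)\le\La(s/8)+O(1)$.

Now let $c=1/32$, and let $j_0$ be the largest index with $4^{j_0}s\le8$. We have $1-e^{-x}\ge x/16$ on $[0,8]$. So $I_j(0)(1-e^{-4^js})\ge2csf_j(0)$ for $j\le j_0$, and
\[ I_j(cs)\ge I_j(0)-csf_j(0)\ge I_j(0)e^{-4^js}+csf_j(0)\qquad(j\le j_0). \]
The rest of $\Psi(cs)$ is the integral of the non-negative function $\nu-\sum_{j\le j_0}f_j$. Restricting it to $[cs,2cs]$, we see that it is at least $cs\big(\nu(s/2)-\sum_{j\le j_0}f_j(0)\big)$. Adding up,
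\[ \Psi(cs)\ge\sum_{j\le j_0}I_j(0)e^{-4^js}+cs\,\nu(s/2). \]
Finally, by (3),
\[ \sum_{j>j_0}I_j(0)e^{-4^js}\le8\nu(s/2)\sum_{j>j_0}4^{-j}e^{-4^js/2}\le\tfrac43e^{-4}s\,\nu(s/2)\le cs\,\nu(s/2). \]
Thus $\La(s)\le\Psi(cs)$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of theorems \ref{main0} and \ref{mainp}]
In both theorems, (2) implies (3) by corollary \ref{nec}.

In theorem \ref{mainp}, (1) implies (2) by theorem \ref{JQ}. In theorem \ref{main0}, divide the Lie ring $\bigoplus_nG_n/G_{n+1}$ by its torsion and tensor it with $k$. The result is generated in degree one and has counting function $\rho_G$. By \eqref{PBW}, its enveloping algebra has growth function $g_{G,\Q}$.

It remains to deduce (1) from (3). With the notation of this section, set
\[ b_j=\lceil\be_j+m_j^{1/4}\rceil+8\cdot4^j. \]
By \eqref{mj} we have $m_j^{1/4}\le b_j\le m_j^2$, and so $\log b_j\le8\cdot4^{j-i}\log b_i$ for $j\ge i$. Let $G$ be given by theorem \ref{ranks}, and let $d_1\le d_2\le\cdots$ be the degrees of $L(G)$. If $b_1+\cdots+b_{j-1}<l\le b_1+\cdots+b_j$, then $4^{j-1}\le d_l\le8K4^j$. Hence
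\[ \Phi(s)=\sum_l\phi(sd_l)\approx\sum_jb_j\phi(4^js). \]
Since $m_j\le\nu(s)e^{4^js}$, we have
\[ 0\le\sum_j(b_j-\be_j)\phi(4^js)=O(1/s)+O\big(\nu(s)^{1/4}\log^2(1/s)\big). \]
The last term is $o(s\nu(s))$, because $\nu(s)\ge s^{-2}$. Proposition \ref{approx} and \eqref{absorb} now give $\Phi\approx\Psi$.

In particular $\Phi$ is finite, so $\log\rho_G(n)=o(n)$. As $\rho_G$ grows at least linearly, $L(G)^\circ$ is infinite dimensional by \eqref{hull}. From theorem \ref{JQ}, proposition \ref{taub} and \eqref{Leg}, we conclude that $g_{G,k}\sim e^{\Phi^*}\sim e^{\Psi^*}\sim e^{S_\theta}$, where $k=\Q$ in the ordinary case.
\end{proof}

\section{Consequences and further questions}\label{secfur}

\subsection{Functions which do not occur}

\begin{corollary}\label{holes}
Let $g$ satisfy the conditions of theorem \ref{main0} or \ref{mainp}. Then, for large $n$, $n^{-1}\log g(n)$ lies between two constant multiples of a convex function of $\log n$. Consequently, every subexponential function is eventually dominated by an increasing submultiplicative function which is equivalent to no graded growth function of a group, and to no growth function of an enveloping algebra.
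\end{corollary}

\begin{proof}
Replace $\theta$ on $(-\infty,1]$ by a supporting line at $1$, and put $r(\la)=\int_0^\infty\theta(\la-v)e^{-v}dv$. This function is convex, and $n\,r(\log n)-S_\theta(n)$ is constant for large $n$. As $S_\theta$ is concave, rescaling $n$ changes it by a bounded factor. This gives the first assertion.

Choose $0=n_1<n_2<\cdots$ with $n_{i+1}\ge e^{i^2}i!\,n_i$. Let $S$ be the concave function with $S(0)=0$ and slope $1/i!$ on $[n_i,n_{i+1}]$. Then $e^S$ is submultiplicative, and it dominates a given subexponential function if the $n_i$ grow fast enough. For $i\ge2$, we have $S(n)/n\le2/i!$ at $n=i!\,n_i$, and $S(n)/n\ge1/i!$ at $n=n_{i+1}$. But $\log n_{i+1}$ is a convex combination of $\log(i!\,n_i)$ and $\log((i+1)!\,n_{i+1})$, in which the first point has weight $o(1)$. If the first assertion applied to $e^S$, it would give $S(n_{i+1})/n_{i+1}=o(1/i!)$, a contradiction.
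\end{proof}

\subsection{Dependence on the characteristic}

By theorem \ref{mainp}, the list of graded growth types beyond the polynomial range is the same for all primes. It contains the list in characteristic zero, and the inclusion is strict.

\begin{corollary}
For every prime $p$, there is a finitely generated group $G$ such that $g_{G,\F_p}$ is not equivalent to $g_{H,\Q}$ for any finitely generated group $H$.
\end{corollary}

\begin{proof}
Let $\la_1=2$ and $\la_{i+1}=e^{\la_i}$, and let $G$ realize the profile
\[ \theta(\la)=e^{-\la/2}+\sum_i\la_i^{-2}\max(\la_i-\la,0). \]
At $n=e^{\la_i}$ we have $S_\theta(n)\ge cn/\log^2n$, while $S_\theta(Cn)-S_\theta(n)=O(\sqrt n)$ for every fixed $C$. Suppose that $e^{S_\theta}\sim e^{S_\eta}$, with constant $C$, for a regular profile $\eta$. Regularity gives $S_\eta(ex)-S_\eta(x)\ge x\,\eta(\log x)\ge S_\eta(x)/\log x$. For $x=Cn$ we obtain
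\[ S_\theta(eC^2n)-S_\theta(n)\ge S_\eta(eCn)-S_\eta(Cn)\ge S_\theta(n)/\log(Cn), \]
which is impossible for large $i$.
\end{proof}

\subsection{Special classes of groups}

Our construction controls the nilpotent quotients of $G$ and nothing else. In particular, it gives no upper bound for the word growth. It would be interesting to know which profiles come from groups of intermediate word growth. One can ask the same question for solvable groups and for finitely presented groups.

\begin{thebibliography}{SmBa}

\bibitem[AG]{AG} \emph{Algebraic growth of groups and Vershik's conjecture}, preprint, arXiv:2612.24229.

\bibitem[BaGr]{BaGr} L. Bartholdi, R. Grigorchuk, \emph{Lie methods in growth of groups and groups of finite width}, in: Computational and geometric aspects of modern algebra, Cambridge Univ. Press, 2000; arXiv:math/0002010.

\bibitem[BeZe]{BeZe} J. Bell, E. Zelmanov, \emph{On the growth of algebras, semigroups, and hereditary languages}, Invent. Math. \textbf{224} (2021), 683--697.

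\bibitem[ClKo]{ClKo} J. Clunie, T. K\"ovari, \emph{On integral functions having prescribed asymptotic growth. II}, Canad. J. Math. \textbf{20} (1968), 7--20.

\bibitem[GHL]{GHL} N. Guay, D. Hernandez, S. Loktev, \emph{Double affine Lie algebras and finite groups}, Pacific J. Math. \textbf{243} (2009), 1--41.

\bibitem[Gr]{Gr} R. Grigorchuk, \emph{On the Hilbert--Poincar\'e series of graded algebras associated with groups}, Mat. Sb. \textbf{180} (1989), no. 2, 207--225.

\bibitem[Gre]{Gre} B. Greenfeld, \emph{On the growth of Lie algebras and Jordan algebras}, arXiv:2609.12852.

\bibitem[Je]{Je} S. Jennings, \emph{The structure of the group ring of a $p$-group over a modular field}, Trans. Amer. Math. Soc. \textbf{50} (1941), 175--185.

\bibitem[KaLo]{KaLo} C. Kassel, J.-L. Loday, \emph{Extensions centrales d'alg\`ebres de Lie}, Ann. Inst. Fourier \textbf{32} (1982), no. 4, 119--142.

\bibitem[KaPa]{KaPa} M. Kassabov, I. Pak, \emph{Groups of oscillating intermediate growth}, Ann. of Math. (2) \textbf{177} (2013), 1113--1145.

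\bibitem[Li]{Li} A. Lichtman, \emph{Growth in enveloping algebras}, Israel J. Math. \textbf{47} (1984), no. 4.

\bibitem[Pe1]{Pe1} V. Petrogradsky, \emph{Intermediate growth in Lie algebras and their enveloping algebras}, J. Algebra \textbf{179} (1996), 459--482.

\bibitem[Pe2]{Pe2} V. Petrogradsky, \emph{Growth of finitely generated polynilpotent Lie algebras and groups, generalized partitions, and functions analytic in the unit circle}, Internat. J. Algebra Comput. \textbf{9} (1999), 179--212.

\bibitem[Pe3]{Pe3} V. Petrogradsky, \emph{Nil restricted Lie algebras of oscillating intermediate growth}, arXiv:2004.05157.

\bibitem[Qu]{Qu} D. Quillen, \emph{On the associated graded ring of a group ring}, J. Algebra \textbf{10} (1968), 411--418.

\bibitem[Sm]{Sm} M. Smith, \emph{Universal enveloping algebras with subexponential but not polynomially bounded growth}, Proc. Amer. Math. Soc. \textbf{60} (1976), 22--24.

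\bibitem[SmBa]{SmBa} A. Smoktunowicz, L. Bartholdi, \emph{Images of Golod--Shafarevich algebras with small growth}, Q. J. Math. \textbf{65} (2014), 421--438.

\end{thebibliography}
\end{document}
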